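\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Mp}{\mathcal M_0^p(\R^N)}
\newcommand{\Mo}{\mathcal M_0^2(\R^N)}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Qc}{\mathcal Q}
\newcommand{\Wc}{\mathcal W}
\newcommand{\lb}{\lambda}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator*{\esup}{ess\,sup}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}

\title{On the degree of compactness of Sobolev embeddings\\ and the torsion function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\mu$ be a capacitary measure on $\R^N$ and $w_\mu$ its torsion function. Bucur and Buttazzo showed that $w_\mu$ decides whether the Sobolev space $W^{1,p}_\mu$ embeds compactly in $L^p$ or in $L^1$. We prove that the distribution function of $w_\mu$ determines, up to constants independent of $\mu$, all the entropy numbers of the embedding in $L^q$, for every $1<p<\infty$ and every subcritical $q\ge1$. For $p=2$ we obtain two-sided Cwikel--Lieb--Rozenblum and Lieb--Thirring inequalities in which the effective potentials are the optimal multiples of $1/w_\mu$. In particular, the landscape law of David, Filoche and Mayboroda holds for all nonnegative potentials with no error term, and the torsional rigidity of any open set is comparable to $\sum_k\lb_k^{-1-N/2}$.
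\end{abstract}

\section{Introduction}

The compactness of the embeddings of $W^{1,p}_0(\Omega)$, for an unbounded open set $\Omega$, and the discreteness of the spectrum of $-\Delta+V$, for $V\ge0$, are two instances of one question about the energy
$$E_\mu(u)=\int_{\R^N}|\nabla u|^p\,dx+\int_{\R^N}|u|^p\,d\mu ,$$
where $\mu$ is a capacitary measure. Bucur and Buttazzo \cite{BB} answered it by means of the torsion function $w_\mu$, the formal solution of
$$-\Delta_pw+\mu w^{p-1}=1 .$$
In their setting $\mu$ dominates the Lebesgue measure. They proved that the embedding in $L^p$ is compact if and only if $w_\mu$ tends to zero at infinity, and that the embedding in $L^1$ is compact if and only if $w_\mu\in L^1$. For open sets, Brasco and Ruffini \cite{BR} extended this to all $1\le q\le p$, with two-sided bounds for the norm of the embedding. For $p=q=2$ the norm is governed by
\begin{equation}\label{first}
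1\le\lb_1(\mu)\,\|w_\mu\|_\infty\le K_N,
\end{equation}
where $K_N$ denotes the best constant; see \cite{vdBC,Vogt}, and \cite{vdBB} for $p\ne2$.

We show that $w_\mu$ also determines \emph{how} compact the embedding is. For $p=2$ and $N\ge3$, the number $\Nc_\mu(\lb)$ of eigenvalues of $-\Delta+\mu$ below $\lb$ satisfies
\begin{equation}\label{clr}
c_N\int_{\R^N}\Big(\lb-\frac{K_N}{w_\mu}\Big)_+^{N/2}dx\ \le\ \Nc_\mu(\lb)\ \le\ C_N\int_{\R^N}\Big(\lb-\frac1{w_\mu}\Big)_+^{N/2}dx
\end{equation}
for every $\mu$ and every $\lb>0$. So \eqref{first} extends to the whole spectrum with the same two constants $1$ and $K_N$, and neither can be improved. In dimensions $1$ and $2$ the lower bound is unchanged, and the upper bound holds for Riesz means. For general $p$ and $q$ we give a formula, exact up to constants, for every entropy number of the embedding.

The closest earlier results concern Schr\"odinger operators, for which $w_\mu$ is called the landscape function. David, Filoche and Mayboroda \cite{DFM} compared the counting function on a torus with the number of cubes of side about $\lb^{-1/2}$ on which $\max w\ge1/\lb$. Their lower bound contains a negative error term. They remove it when $w^2$ satisfies a doubling condition and, in expectation, for Anderson potentials. Bachmann, Froese and Schraven \cite{BFS1,BFS2} replaced the number of cubes by the measure of the level sets of $w$, under Kato-type and doubling conditions on the potential or a Harnack inequality for $w$. In \cite{BFS2} they also prove the upper bound in \eqref{clr} for potentials in the Kato class, with a constant proportional to $(\sup w/\inf w)^N$. The potentials of \cite{BFS2} may change sign, which we do not allow. For nonnegative potentials we remove all these hypotheses; this is what allows us to cover Dirichlet problems, where $\inf w=0$. For open sets, van den Berg \cite{vdB} proved $\int w\,dx\ge c_N\sum_k\lb_k^{-1-N/2}$, and we obtain the reverse inequality.

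Estimates of a different kind are available in terms of capacities, in the work of Maz'ya and Otelbaev (see \cite{Mazya}), and in terms of packing numbers for quasi-bounded domains \cite{LS}.

Section \ref{s2} contains the preliminaries. The results for $p=2$ are stated in Sections \ref{s3} and \ref{s4} and proved in Section \ref{s5}. The last section treats general $p$ and $q$.

\section{The space $W^{1,p}_\mu$ and its torsion function}\label{s2}

Let $N\ge1$, $1<p<\infty$ and $p'=p/(p-1)$. The letters $c,C$ denote positive constants that depend only on $N$ and on the exponents involved, never on $\mu$. We write $A\asymp B$ if $cB\le A\le CB$; both sides may be infinite. Integrals with no indicated domain are over $\R^N$.

The class $\Mp$ of capacitary measures consists of the Borel measures with values in $[0,+\infty]$ that vanish on sets of zero $p$-capacity. Sobolev functions are identified with their quasi-continuous representatives, and q.e.\ stands for quasi-everywhere. We set $W^{1,p}_\mu=W^{1,p}(\R^N)\cap L^p(\mu)$. By truncation and cut-off, bounded functions with compact support are dense in this space for the norm $(E_\mu(u)+\|u\|_p^p)^{1/p}$.

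For an open set $D$, let $\mu\lceil D$ be the measure obtained by adding to $\mu$ the value $+\infty$ on the sets that meet $\R^N\setminus D$ in positive capacity. Then $W^{1,p}_{\mu\lceil D}=W^{1,p}_\mu\cap W^{1,p}_0(D)$. If $D$ is bounded, there is a unique $v=w_{\mu\lceil D}\ge0$ in this space such that
\begin{equation}\label{eq}
\int|\nabla v|^{p-2}\nabla v\cdot\nabla\phi\,dx+\int v^{p-1}\phi\,d\mu=\int\phi\,dx\qquad\forall\phi\in W^{1,p}_{\mu\lceil D}.
\end{equation}
By the comparison principle (see \cite{DM}), it increases with $D$ and decreases when $\mu$ increases. We define
$$w_\mu=\sup_{R>0}w_{\mu\lceil B_R}\in[0,+\infty].$$
The norm and the torsion function of \cite{BB} are the ones we associate with $\mu+dx$, so their setting is a particular case of ours.

The function $\rho_\mu=w_\mu^{1/p'}$ scales like a length. Let $\Qc_t$ be the grid of open cubes $t(z+(0,1)^N)$, $z\in\Z^N$. We put
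$$m_\mu(t)=|\{\rho_\mu>t\}|,\qquad n_\mu(t)=\#\big\{Q\in\Qc_t:\ \esup_Q\rho_\mu>t\big\},$$
so that $t^{-N}m_\mu(t)\le n_\mu(t)$. We also put, with $\sup\emptyset=0$,
\begin{equation}\label{tk}
t_k=\sup\{t>0:\ m_\mu(t)\ge kt^N\},\qquad k=1,2,\dots
\end{equation}
Since $m_\mu$ is nonincreasing, $m_\mu(t)\ge kt^N$ for $t<t_k$ and $m_\mu(t)<kt^N$ for $t>t_k$.

The following facts are known. Item 3 is the torsional Hardy inequality of \cite{BR}, and item 4 is a form of the identity used in \cite{ADFJM}. We include the proofs, since we need them for measures. We use the convention $0/0=0$.

\begin{lem}\label{basic}
Let $\mu\in\Mp$, let $D$ be a bounded open set and let $v=w_{\mu\lceil D}$.
\begin{enumerate}
\item For every Lipschitz function $\zeta\ge0$ with compact support,
$$\int\zeta^p|\nabla v|^p\,dx+E_\mu(\zeta v)\le C\int\big(\zeta^pv+|\nabla\zeta|^pv^p\big)\,dx .$$
\item The function $v$ is bounded and, for every ball $B(y,r)\subset\R^N$,
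$$\esup_{B(y,r/2)}v\le C_0\Big(r^{-N}\int_{B(y,r)}v^p\,dx\Big)^{1/p}+C_0r^{p'} .$$
\item For every $u\in W^{1,p}_\mu$ we have $\int|u|^p\rho_\mu^{-p}\,dx\le E_\mu(u)$.
\item If $p=2$ and $u\in W^{1,2}_{\mu\lceil D}$ is bounded, then
$$\int_{\{v>0\}}\frac{|v\nabla u-u\nabla v|^2}{v^2}\,dx+\int\frac{u^2}{v}\,dx\le E_\mu(u).$$
\end{enumerate}
\end{lem}

\begin{proof}
For item 1, take $\phi=\zeta^pv$ in \eqref{eq} and use Young's inequality.

Next take $\phi=\psi\min\{v/\eps,1\}$ with $0\le\psi\in C_c^\infty(\R^N)$ and let $\eps\to0$. This gives $-\Delta_pv\le1$ weakly in $\R^N$. For $p\le N$, item 2 is then the classical local bound for nonnegative subsolutions \cite[Chapter 3]{MZ}. For $p>N$ it follows from item 1 and Morrey's inequality.

Finally, let $u\in W^{1,p}_{\mu\lceil D}$ be bounded and take $\phi=|u|^p(v+\eps)^{1-p}$. We have $v^{p-1}\phi\le|u|^p$. By Young's inequality, $|\nabla v|^{p-2}\nabla v\cdot\nabla\phi\le|\nabla u|^p$, and for $p=2$ the difference of the two sides is $|\nabla u-u\nabla v/(v+\eps)|^2$. Fatou's lemma gives item 4 and $\int|u|^pv^{1-p}dx\le E_\mu(u)$. Item 3 follows from $v\le w_\mu$ and density.
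\end{proof}

For $p=2$ we write $H^1_\mu=W^{1,2}_\mu$. Let $H_\mu=-\Delta+\mu$ be the self-adjoint operator associated with $E_\mu$ in the closure of $H^1_\mu$ in $L^2(\R^N)$, and let $\lb_1(\mu)\le\lb_2(\mu)\le\dots$ be its min-max values. We set
$$\Nc_\mu(\lb)=\#\{k:\lb_k(\mu)<\lb\},\qquad
\Tr(H_\mu-\lb)_-^\gamma=\gamma\int_0^\lb\tau^{\gamma-1}\Nc_\mu(\lb-\tau)\,d\tau\quad(\gamma>0).$$
For $\gamma=0$ the trace stands for $\Nc_\mu(\lb)$. Discreteness of the spectrum is not assumed. Finally,
$$K_N=\sup\big\{\lb_1(\mu)\|w_\mu\|_\infty:\ \mu\in\Mo,\ 0<\lb_1(\mu)<\infty\big\}.$$
The choice $\mu=dx$ shows that $K_N\ge1$. The results of Vogt \cite{Vogt} give $N/8\le K_N\le N/8+0.61\sqrt N+1$. We only need that $K_N$ is finite, and this is proved again below.

\section{Two-sided estimates in the linear frame}\label{s3}

In this section and the next one $p=2$, so $\rho_\mu=\sqrt{w_\mu}$. The main results are the following.

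\begin{thm}\label{t1}
Let $\mu\in\Mo$ and $\lb>0$. For every $\gamma\ge0$,
\begin{equation}\label{low}
\Tr(H_\mu-\lb)_-^\gamma\ge c\int\Big(\lb-\frac{K_N}{w_\mu}\Big)_+^{\gamma+N/2}dx .
\end{equation}
If $\gamma\ge1/2$ for $N=1$, $\gamma>0$ for $N=2$, or $\gamma\ge0$ for $N\ge3$, then
\begin{equation}\label{up}
\Tr(H_\mu-\lb)_-^\gamma\le C\int\Big(\lb-\frac{1}{w_\mu}\Big)_+^{\gamma+N/2}dx .
\end{equation}
\end{thm}

\begin{thm}\label{t2}
For every $N\ge1$, $\mu\in\Mo$ and $t>0$,
$$(Ct)^{-N}m_\mu(Ct)\le n_\mu(Ct)\le\Nc_\mu(t^{-2})\le(ct)^{-N}m_\mu(ct).$$
Consequently $\lb_k(\mu)\asymp t_k^{-2}$, uniformly in $k$.
\end{thm}

The examples below show that the factors $K_N$ and $1$ and the range of $\gamma$ in Theorem \ref{t1} are optimal. We make no claim about the best values of $c$ and $C$.

\begin{exmp}
Let $K<K_N$. Choose $\mu$ with $\lb_1(\mu)\|w_\mu\|_\infty>K$ and take $\lb=\lb_1(\mu)$. The trace vanishes, while $\lb-K/w_\mu>0$ on a set of positive measure. Hence \eqref{low} fails with $K$ in place of $K_N$, whatever the constant $c$.
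\end{exmp}

\begin{exmp}
Let $K>1$ and $\mu=dx$, so that $w_\mu=1$. For $1<\lb<K$ the trace is infinite and $(\lb-K/w_\mu)_+=0$. Hence \eqref{up} fails with $K/w_\mu$ in place of $1/w_\mu$.
\end{exmp}

\begin{exmp}
Let $0\le f\in C_c^\infty(\R^N)$, $f\not\equiv0$, and set $w=1+\eps f$ and $\mu=w^{-1}(1+\Delta w)\,dx$. For small $\eps$ the density of $\mu$ is at least $1/2$, so $w_\mu$ is the only bounded solution of the torsion equation, that is, $w_\mu=w$. For $\lb=1$ the integral in \eqref{up} is $O(\eps^{\gamma+N/2})$. On the other hand,
$$E_\mu(w\phi)-\int(w\phi)^2dx=\int w^2|\nabla\phi|^2dx-\eps\int fw\phi^2dx .$$
If $N=2$, there are functions $\phi$ equal to $1$ on the support of $f$ with arbitrarily small Dirichlet integral. So $\Nc_\mu(1)\ge1$, and \eqref{up} fails for $\gamma=0$. If $N=1$, the choice $\phi=e^{-\beta|x|}$ with $\beta=\frac\eps4\int f\,dx$ shows that $1-\lb_1(\mu)$ is at least of order $\eps^2$. So \eqref{up} fails for $\gamma<1/2$.
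\end{exmp}

\section{Further remarks and applications}\label{s4}

Theorem \ref{t2} contains the compactness criterion of \cite[Theorem 3.1]{BB}. Indeed, $H_\mu$ has compact resolvent if and only if $\Nc_\mu$ is finite everywhere. This is equivalent to the finiteness of $n_\mu(t)$ for every $t$, which means that $w_\mu$ tends to zero at infinity. It is also equivalent to the finiteness of $m_\mu(t)$ for every $t$.

One motivation of \cite{BB} was to show that a finite torsional rigidity $P(\mu)=\int w_\mu\,dx$ forces the spectrum to be discrete. We can now say exactly what this condition means for the spectrum.

\begin{cor}\label{schatten}
For every $\mu\in\Mo$ and $r>0$,
$$\int w_\mu^r\,dx\asymp\sum_{k\ge1}\lb_k(\mu)^{-r-N/2}.$$
In particular, $P(\mu)$ is finite if and only if $H_\mu^{-1}$ belongs to the Schatten class of exponent $1+N/2$.
\end{cor}

\begin{proof}
The sum equals $(2r+N)\int_0^\infty t^{2r+N-1}\Nc_\mu(t^{-2})\,dt$. By Theorem \ref{t2} this is comparable to $2r\int_0^\infty t^{2r-1}m_\mu(t)\,dt=\int w_\mu^r\,dx$.
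\end{proof}

Together with \cite[Theorem 3.2]{BB}, this shows that the inclusion $H^1_\mu\subset L^1(\R^N)$ depends only on the spectrum of $H_\mu$.

Our method also applies in the periodic setting of \cite{DFM}.

\begin{cor}\label{torus}
Let $V\ge0$, $V\not\equiv0$, be bounded and $R_0\Z^N$-periodic, and let $u$ be the periodic solution of $-\Delta u+Vu=1$. Let $R_0/t$ be a positive integer. Then the number of cubes $Q\in\Qc_t$ in $(0,R_0)^N$ with $\sup_Qu>t^2/4$ is at most the number of periodic eigenvalues of $-\Delta+V$ below $C_Nt^{-2}$.
\end{cor}

In the notation of \cite{DFM} this gives $N_u(c_N\lb)\le N(\lb)$. So the conclusion of their theorem for doubling landscapes holds for all the potentials they consider, with dimensional constants.

\section{Proofs of the main results}\label{s5}

The first two lemmas hold for every $p$ and will be used again in Section \ref{s6}. We call a cube $Q\in\Qc_t$ \emph{active} if there is $u\in W^{1,p}_{\mu\lceil Q}$ with
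\begin{equation}\label{active}
E_\mu(u)\le\Lambda t^{N-p},\qquad|\{u\ge1\}|\ge t^N/\Lambda .
\end{equation}
Here $\Lambda=\Lambda(N,p)$ is fixed in the proof of the next lemma. We denote by $A_\mu(t)$ the number of active cubes in $\Qc_t$.

As in \cite{BB,DFM}, our test functions are localizations of the torsion function. They are useful only where this function is doubling. The point of the lemma is that doubling holds automatically on certain maximal balls, and that a fixed dilation of these balls covers everything. The selection of the centres is in the spirit of Ekeland's principle and of the doubling lemma of \cite{PQS}.

\begin{lem}\label{cover}
Let $\mu\in\Mp$, $v=w_{\mu\lceil B_R}$, $\rho=v^{1/p'}$ and $a=1+2\sqrt N$. There is an at most countable family of disjoint balls $D_i=B(y_i,ar_i)$ with the following properties.
\begin{enumerate}
\item[(a)] For a.e.\ $x$ with $\rho(x)>0$ there is $i$ with $\rho(x)\le2r_i$ and $B(x,a\rho(x))\subset B(y_i,5ar_i)$.
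\item[(b)] For every $i$ we have $|D_i\cap\{\rho\ge cr_i\}|\ge cr_i^N$.
\item[(c)] For $0<t\le2r_i$, the ball $D_i$ contains at least $c(r_i/t)^N$ active cubes of $\Qc_t$.
\end{enumerate}
\end{lem}

\begin{proof}
The function $\bar\rho(x)=\lim_{r\to0}\esup_{B(x,r)}\rho$ is bounded, upper semicontinuous and compactly supported, and $\bar\rho\ge\rho$ a.e. Call $y$ a \emph{peak} if
$$\bar\rho(y)>0\qquad\text{and}\qquad\bar\rho(z)\le\bar\rho(y)+|z-y|\quad\forall z\in\R^N.$$
If $\bar\rho(x)>0$, let $y$ be a maximum point of $z\mapsto\bar\rho(z)-|z-x|$. Then $\bar\rho(x)+|x-y|\le\bar\rho(y)$, and $y$ is a peak by the triangle inequality. In particular $B(x,a\bar\rho(x))\subset B(y,a\bar\rho(y))$.

Apply the Vitali covering lemma to the balls $B(y,a\bar\rho(y))$ centred at the peaks. It gives a disjoint subfamily $(D_i)$, with $r_i=\bar\rho(y_i)$, such that each of these balls meets some $D_i$ of at least half its radius. This proves (a).

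Fix $i$ and write $y=y_i$, $r=r_i$. Since $y$ is a peak,
\begin{equation}\label{peak}
v\le\big((1+a)r\big)^{p'}\quad\text{a.e.\ in }D_i .
\end{equation}
Choose $\theta\in(0,1]$ with $C_0\theta^{p'}\le1/2$. Since $\esup_{B(y,\theta r/2)}v\ge r^{p'}$, item 2 of Lemma \ref{basic} on $B(y,\theta r)$ gives $\int_{B(y,r)}v^p\,dx\ge cr^{N+pp'}$. Together with \eqref{peak}, this shows that for some $c_1=c_1(N,p)>0$ the set
$$Y=B(y,r)\cap\{v\ge c_1r^{p'}\}$$
has measure at least $c_1r^N$. This is (b).

Let $t\le2r$. The cubes $Q\in\Qc_t$ that meet $B(y,r)$ lie in $D_i$. Fix $\eta=\eta(N,p)\in(0,1)$ with $(N+1)\eta|D_i|\le c_1r^N/2$, and let $Q'$ be the cube concentric with $Q$ of side $(1-\eta)t$. The sets $Q\setminus Q'$ have total measure at most $N\eta|D_i|$. The sets $Y\cap Q'$ of measure less than $\eta t^N$ have total measure at most $\eta|D_i|$. Hence at least $\frac{c_1}2(r/t)^N$ of these cubes satisfy $|Y\cap Q'|\ge\eta t^N$.

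For such a cube take $\zeta\in C_c^\infty(Q)$ with $0\le\zeta\le1$, $\zeta=1$ on $Q'$ and $|\nabla\zeta|\le C/t$. The function $u=\zeta v/(c_1r^{p'})$ is at least $1$ on $Y\cap Q'$. By item 1 of Lemma \ref{basic} and \eqref{peak},
$$E_\mu(u)\le Cr^{-pp'}\big(r^{p'}+t^{-p}r^{pp'}\big)t^N=C(r^{-p}+t^{-p})t^N\le Ct^{N-p}.$$
So \eqref{active} holds if $\Lambda$ is large enough, and (c) follows.
\end{proof}

\begin{lem}\label{count}
There is $\kappa=\kappa(N,p)$, the reciprocal of a positive integer, such that $n_\mu(t)\le A_\mu(\kappa t)$ for all $\mu\in\Mp$ and $t>0$.
\end{lem}

\begin{proof}
Use the notation of Lemma \ref{cover}. If $Q\in\Qc_t$ and $\esup_Q\rho>t$, then by (a) $Q\subset B(y_i,5ar_i)$ for some $i$ with $2r_i>t$. Hence, by (c), for every $\kappa\le1$,
$$t^Nn_{\mu\lceil B_R}(t)\le C\sum_{2r_i>t}r_i^N\le C(\kappa t)^NA_\mu(\kappa t).$$
Choose $\kappa$ with $C\kappa^N\le1$ and let $R\to\infty$.
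\end{proof}

For the rest of this section $p=2$. A function satisfying \eqref{active} has Rayleigh quotient at most $\Lambda^2t^{-2}$, and functions attached to different cubes have disjoint supports. By the min-max principle and Lemma \ref{count},
\begin{equation}\label{box}
n_\mu(C_*t)\le\Nc_\mu(t^{-2}),\qquad C_*=2\Lambda/\kappa .
\end{equation}
In particular, $\|w_\mu\|_\infty>C_*^2t^2$ implies $\lb_1(\mu)<t^{-2}$. Thus $K_N\le C_*^2<\infty$.

\begin{proof}[Proof of Theorem \ref{t1}, lower bound]
The case $\gamma>0$ follows from the case $\gamma=0$ by integration. By scaling we may take $\lb=1$. By monotone convergence we may replace $\mu$ by $\mu\lceil B_R$. Write $w=w_\mu$, $K=K_N$, $k=\Nc_\mu(1)$ and $M=C_*^2$. By \eqref{box}, $w\le M$ a.e.\ outside a union $Z$ of at most $k$ cubes of side $C_*$.

Let $\ell=\max\{C_*,\sqrt{8NK}\}$ and fix an integer $j\ge1$. For $Q\in\Qc_{j\ell}$, let $3Q$ be the concentric open cube of triple side. Call $Q$ \emph{exceptional} if $3Q$ meets $Z$ or if $\lb_1(\mu\lceil3Q)<1$. The cubes $3Q$ split into $3^N$ disjoint families, so there are at most $Ck$ exceptional cubes. We claim that on every other cube
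\begin{equation}\label{decay}
w\le K+2^{-j}M\quad\text{a.e.\ in }Q .
\end{equation}

Let $v=w_{\mu\lceil3Q}$ and $h=w-v\ge0$. By the definition of $K_N$ we have $v\le K$. Moreover $h\le M$ a.e.\ in $3Q$, and $E_\mu(h,\psi)=0$ for all $\psi\in H^1_{\mu\lceil3Q}$, where $E_\mu(\cdot,\cdot)$ is the bilinear form. Given a ball $B=B(z,\ell)\subset3Q$, put
$$S=\esup_Bh,\qquad\varphi(x)=S\ell^{-2}\big(|x-z|^2+2Nv(x)\big),\qquad\psi=\big(\min\{h,S\}-\varphi\big)_+ .$$
Then $\psi=0$ q.e.\ outside $B$ and $\psi=(h-\varphi)_+\le h$ q.e.\ in $B$, so $\psi\in H^1_{\mu\lceil B}$. Since $\Delta|x-z|^2=2N$ and $E_\mu(v,\psi)=\int\psi\,dx$, we have $E_\mu(\varphi,\psi)\ge0$. The integrals are finite because $0\le\varphi\le h$ where $\psi>0$. Therefore
$$E_\mu(\psi)=E_\mu(h-\varphi,\psi)\le0,$$
and $h\le\varphi$ in $B$. In particular $h\le S(1/4+2NK\ell^{-2})\le S/2$ a.e.\ in $B(z,\ell/2)$.

So the essential supremum of $h$ on $\{x\in3Q:\operatorname{dist}(x,\partial(3Q))>i\ell\}$ is at least halved each time $i$ increases by one. After $j$ steps we obtain \eqref{decay}.

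It follows that $|\{w>K+2^{-j}M\}|\le Cj^Nk$ for every $j\ge1$. Since $(1-K/w)_+\le\min\{1,(w-K)_+\}$,
$$\int\Big(1-\frac Kw\Big)_+^{N/2}dx\le|\{w>K+M/2\}|+\sum_{j\ge1}(2^{-j}M)^{N/2}\,|\{w>K+2^{-j-1}M\}|\le Ck .\qedhere$$
\end{proof}

We turn to the upper bound. Item 3 of Lemma \ref{basic} gives $H_\mu\ge-\theta\Delta+(1-\theta)/w_\mu$ for $0<\theta<1$. This leads to \eqref{up} only with $(1-\theta)/w_\mu$ in place of $1/w_\mu$, and with a constant that blows up as $\theta\to0$. The next lemma recovers the low frequencies of the kinetic energy without this loss.

\begin{lem}\label{lowfreq}
Let $V=(1-1/w_\mu)_+$ and
$$F(u)=E_\mu(u)-\int u^2\,dx+4\int Vu^2\,dx .$$
Then
$$F(u)\ge c\int\frac{|\xi|^2}{1+|\xi|^2}\,|\hat u(\xi)|^2\,d\xi\qquad\forall u\in H^1_\mu .$$
\end{lem}

\begin{proof}
By density we may assume that $u$ is bounded and has compact support in some $B_R$. Let $\mu'=\mu+1_{\{w_\mu>2\}}dx$ and $v=w_{\mu'\lceil B_R}$. By item 3 of Lemma \ref{basic}, $\lb_1(\mu')\ge1/2$. Hence
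$$v\le2K_N,\qquad v\le w_\mu .$$
Put $X=v\nabla u-u\nabla v$. By item 4 of Lemma \ref{basic} applied to $\mu'$, both $u$ and $X$ vanish a.e.\ on $\{v=0\}$. Using also $|1-1/v|=1/v-1+2(1-1/v)_+$, we get
$$\int_{\{v>0\}}\Big(\frac{|X|^2}{v^2}+\Big|1-\frac1v\Big|u^2\Big)dx\le E_{\mu'}(u)-\int u^2dx+2\int\Big(1-\frac1v\Big)_+u^2dx\le F(u).$$
The last step uses $1_{\{w_\mu>2\}}\le2V$ and $v\le w_\mu$. Since $v\le2K_N$, it follows that
\begin{equation}\label{XF}
\int|X|^2dx+\int(1-v)^2u^2dx\le CF(u).
\end{equation}

Now write $u=v(3-2v)u+(1-2v)(1-v)u$ and differentiate the first term. This gives the identity
$$\nabla u=(3-2v)X+6(1-v)u\,\nabla v+\nabla\big[(1-2v)(1-v)u\big].$$
Let $\Psi\in C_c^\infty(\R^N;\R^N)$. Item 1 of Lemma \ref{basic} with $\zeta=|\Psi|$ gives $\int|\Psi|^2|\nabla v|^2dx\le C\|\Psi\|_{H^1}^2$. We multiply the identity by $\Psi$, integrate the last term by parts and use \eqref{XF}:
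$$\Big|\int\nabla u\cdot\Psi\,dx\Big|\le CF(u)^{1/2}\Big(\|\Psi\|_2+\big\||\Psi||\nabla v|\big\|_2+\|\operatorname{div}\Psi\|_2\Big)\le CF(u)^{1/2}\|\Psi\|_{H^1}.$$
Thus $\|\nabla u\|_{H^{-1}}^2\le CF(u)$, which is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}, upper bound]
We use the classical Cwikel--Lieb--Rozenblum and Lieb--Thirring inequalities (see \cite{FLW}): for $\gamma$ and $N$ as in the statement and $W\ge0$,
\begin{equation}\label{LT}
\Tr(-\Delta-W)_-^\gamma\le L_{\gamma,N}\int W^{\gamma+N/2}dx .
\end{equation}
Take $\lb=1$, and let $V$ and $F$ be as in Lemma \ref{lowfreq}. Let $T\ge0$ be the operator associated with $F$ in the closure of $H^1_\mu$ in $L^2(\R^N)$. For $\tau>0$ let $G_\tau$ be $(T+\tau)^{-1}$, extended by zero on the orthogonal complement, and let $J_\tau=(\tau-\Delta)^{-1}$. We have
$$\langle G_\tau f,f\rangle=\sup_{u\in H^1_\mu}\big(2\langle f,u\rangle-F(u)-\tau\|u\|_2^2\big).$$
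Let $0<\tau<1$. Lemma \ref{lowfreq} and the inequality $F(u)+2\|u\|_2^2\ge\|u\|_{H^1}^2$ give, in the sense of quadratic forms,
$$G_\tau\le C(1+J_\tau),\qquad G_2^2\le G_2\le J_1\le J_\tau .$$
By distinguishing $x\ge2$ and $x\le2$, one checks that
$$\frac1{x+\tau}\le\frac2{x+2}+\frac{16}{(x+2)^2(x+\tau)}\qquad(x\ge0).$$
Hence
\begin{equation}\label{res}
G_\tau\le2G_2+16\,G_2G_\tau G_2\le C_1\big(J_\tau+G_2J_\tau G_2\big).
\end{equation}

The operator $G_2$ is the inverse of $-\Delta+\mu+1+4V$, so $|G_2f|\le J_1|f|$ a.e.\ by the comparison principle. Since $J_1$ is the convolution with an even probability density, $|G_2f|^2\le J_1(f^2)$. Therefore
\begin{equation}\label{Vt}
\int V|G_2f|^2dx\le\int\widetilde Vf^2dx,\qquad\text{where }\widetilde V=J_1V .
\end{equation}

For a bounded nonnegative operator $A$, let $\nu(s,A)$ be the dimension of its spectral subspace for $(s,\infty)$. This quantity is monotone in $A$, and it satisfies $\nu(2s,A+B)\le\nu(s,A)+\nu(s,B)$ and $\nu(s,B^*B)=\nu(s,BB^*)$. The inequality $E_\mu(u)<(1-\tau)\|u\|_2^2$ is the same as $F(u)+\tau\|u\|_2^2<4\int Vu^2dx$. So the Birman--Schwinger principle, \eqref{res} and \eqref{Vt} give, with $s=1/(8C_1)$,
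\begin{align*}
\Nc_\mu(1-\tau)&=\nu\big(\tfrac14,V^{1/2}G_\tau V^{1/2}\big)\\
&\le\nu\big(s,J_\tau^{1/2}VJ_\tau^{1/2}\big)+\nu\big(s,J_\tau^{1/2}G_2VG_2J_\tau^{1/2}\big)\\
&\le\nu\big(s,J_\tau^{1/2}VJ_\tau^{1/2}\big)+\nu\big(s,J_\tau^{1/2}\widetilde VJ_\tau^{1/2}\big).
\end{align*}
The last two terms count the eigenvalues below $-\tau$ of $-\Delta-V/s$ and of $-\Delta-\widetilde V/s$. We integrate against $\gamma\tau^{\gamma-1}d\tau$, or let $\tau\to0$ if $\gamma=0$, and apply \eqref{LT}. Since $\gamma+N/2\ge1$, we have $\|\widetilde V\|_{\gamma+N/2}\le\|V\|_{\gamma+N/2}$, and \eqref{up} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
The lower bound is \eqref{box}. By \eqref{up} with $\gamma=1$,
$$\Nc_\mu(t^{-2})\le t^2\Tr(H_\mu-2t^{-2})_-\le Ct^{-N}m_\mu(t/\sqrt2)\le(ct)^{-N}m_\mu(ct).$$
Finally, $Ct<t_k$ implies $\Nc_\mu(t^{-2})\ge k$, and $ct>t_k$ implies $\Nc_\mu(t^{-2})<k$. Hence $\lb_k(\mu)\asymp t_k^{-2}$.
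\end{proof}

\begin{proof}[Proof of Corollary \ref{torus}]
Let $\mu=V\,dx$. By comparison $w_\mu\le u$, and $w_\mu$ is a periodic solution of the same equation. So $w_\mu=u$. Let $n$ be the number of cubes of $\Qc_{t/2}$ in $(0,R_0)^N$ on which $\sup u>t^2/4$. It is at least the number in the statement. Let $A$ be the number of active cubes of $\Qc_{\kappa t/2}$ in $(0,R_0)^N$.

Put $\mu_j=\mu\lceil(-jR_0,jR_0)^N$. For some $j_0$ we have $\sup w_{\mu_{j_0}}>t^2/4$ on each of the $n$ cubes. By periodicity, monotonicity and Lemma \ref{count}, for $j>j_0$,
$$(2j-2j_0)^Nn\le n_{\mu_j}(t/2)\le A_{\mu_j}(\kappa t/2)\le(2j)^NA .$$
Hence $n\le A$. The active cubes provide $A$ disjointly supported test functions on the torus, with Rayleigh quotients below $C_Nt^{-2}$.
\end{proof}

\section{The general case}\label{s6}

Let $1<p<\infty$ and $1\le q\le\infty$, and set
$$\alpha=\frac1p-\frac1q,\qquad\delta=1-N\alpha .$$
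We give $W^{1,p}_\mu$ the norm $E_\mu^{1/p}$. We denote by $U$ its unit ball and by $I$ its embedding in $L^q(\R^N)$. The entropy number $e_k$ is the infimum of the $\eps>0$ such that $U$ is covered by $2^{k-1}$ balls of $L^q$ of radius $\eps$. The approximation number $a_k$ is the distance from $I$ to the operators of rank less than $k$. Both are $+\infty$ if $U$ is not a bounded subset of $L^q$. We have $e_1=a_1=\|I\|$, and $I$ is compact if and only if $e_k\to0$.

\begin{thm}\label{t3}
Let $\delta>0$ and $\mu\in\Mp$, and let $t_k$ be defined by \eqref{tk}. The following estimates hold for all $k\ge1$, with constants depending only on $N,p,q$.
\begin{enumerate}
\item If $q\le p$ and $1/s=1/q-1/p$, then
$$e_k\asymp a_k\asymp\big\|\min\{\rho_\mu,t_k\}\big\|_{L^s(\R^N)} .$$
For $q=p$ the right-hand side equals $t_k$.
\item If $q>p$, then
$$e_k\asymp\sup_{n\ge k}\ t_n^{\,\delta}\,\min\Big\{1,\frac{\log(e+n/k)}k\Big\}^{\alpha}.$$
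\end{enumerate}
\end{thm}

The earlier criteria correspond to $k=1$ and $k\to\infty$, because $t_1\asymp\|\rho_\mu\|_\infty$ (see Step 1 below) and $\lim_kt_k=\inf\{t:m_\mu(t)<\infty\}$. For $q<p$, the embedding is bounded if and only if it is compact, if and only if $w_\mu\in L^{(p-1)q/(p-q)}$. This is \cite[Theorem 6.2]{BB} for $q=1$, and the criterion of \cite{BR} for open sets. For $q\ge p$, the measure of noncompactness $\lim_ke_k$ is comparable to $(\inf\{t:m_\mu(t)<\infty\})^\delta$.

The condition $\delta>0$ is necessary for compactness, unless $w_\mu=0$. Indeed, $A_\mu(t)\to\infty$ as $t\to0$ by Lemma \ref{count}. If $\delta\le0$, then \eqref{bump} below gives arbitrarily large subsets of $U$ that are uniformly separated in $L^q$.

\begin{exmp}
Suppose that $m_\mu(t)$ is of order $t^{-\theta}$ as $t\to0$, for some $\theta\ge0$. If $q<p$, suppose also that $\theta<s$. Then $t_k$ is of order $k^{-1/(N+\theta)}$, and $e_k$ is of order $k^{-\alpha-\delta/(N+\theta)}$. For $\theta=0$ this is the classical rate $k^{-1/N}$ of bounded domains.
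\end{exmp}

The proof uses three classical facts on entropy and approximation numbers.
\begin{itemize}
\item[(E1)] For every operator and every $r>0$, $\ \sup_{j\le k}j^re_j\le C_r\sup_{j\le k}j^ra_j$ (Carl \cite{Carl}).
\item[(E2)] If $p\le q$ and $k\le n$, the identity $\ell_p^n\to\ell_q^n$ has $e_k\asymp\min\{1,k^{-1}\log(e+n/k)\}^\alpha$ (Sch\"utt \cite{Schutt}).
\item[(E3)] If $q\le p$, the identity $\ell_p^{2k}\to\ell_q^{2k}$ has $e_k\ge ck^{1/s}$ (by comparing volumes) and $a_k\ge k^{1/s}$ (Pietsch \cite{Pietsch}).
\end{itemize}
The formula in item 2 is modelled on the known one for diagonal operators \cite{Kuhn}. The use of piecewise constant approximation goes back to Birman and Solomyak \cite{BS}.

\begin{proof}[Proof of Theorem \ref{t3}]
We write $m=m_\mu$. If $w_\mu=0$ a.e., the space is trivial by item 3 of Lemma \ref{basic}, so we exclude this case. Then $t_k>0$ for all $k$.

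\medskip\noindent\textbf{Step 1: preliminary remarks.}
The sequence $t_k$ is nonincreasing, and
\begin{equation}\label{mono}
k^{1/N}t_k\ \text{ is nondecreasing},\qquad c\|\rho_\mu\|_\infty\le t_1\le\|\rho_\mu\|_\infty .
\end{equation}
For the first assertion, note that if $j\le k$ and $m(t)\ge jt^N$, then $t'=(j/k)^{1/N}t$ satisfies $m(t')\ge kt'^N$. The lower bound for $t_1$ follows from (a) and (b) in Lemma \ref{cover} as $R\to\infty$. The upper bound is obvious.

By \eqref{active}, every active cube $Q\in\Qc_t$ carries a function $u\in W^{1,p}_{\mu\lceil Q}$ with
\begin{equation}\label{bump}
E_\mu(u)=1,\qquad\|u\|_q\ge ct^\delta .
\end{equation}
If $\rho_\mu$ is unbounded, Lemma \ref{count} gives active cubes of every size, so $I$ is unbounded. In this case $t_k=\infty$ for all $k$ by \eqref{mono}, and the right-hand sides are infinite too. From now on $\rho_\mu$ is bounded.

\medskip\noindent\textbf{Step 2: lower bounds.}
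We may assume that $I$ is bounded. Suppose that $f_1,\dots,f_n\in U$ vanish q.e.\ outside pairwise disjoint open sets, and that $\|f_j\|_q\ge\sigma$. After scaling them down we have $\|f_j\|_q=\sigma$. The map $x\mapsto\sum x_jf_j$ is a contraction from $\ell_p^n$ to $W^{1,p}_\mu$. Norming functionals of the $f_j$, acting on the respective sets, define a contraction from $L^q$ to $\ell_q^n$. Hence $e_k$ and $a_k$ are at least $\sigma$ times the corresponding numbers of the identity $\ell_p^n\to\ell_q^n$.

Let $q\ge p$. By Lemma \ref{count} there are at least $n$ active cubes of side $\kappa t_n/2$, so we may take $\sigma=ct_n^\delta$. For $q>p$ the lower bound follows from (E2). For $q=p$ it follows from (E3) and \eqref{mono}, with $n=2k$.

Let $q<p$. Put $t=\theta t_k$, with $\theta\in(0,1/2)$ to be chosen, and apply Lemma \ref{cover}. In each $D_i$ take the active cubes of side $\min\{r_i,t\}$. They are all disjoint, and their sides $\ell_j\le t$ satisfy, by (c) and (a),
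$$\Sigma:=\sum_j\ell_j^{s+N}\ge c\sum_ir_i^N\min\{r_i,t\}^s\ge c\int\min\{\rho_{\mu\lceil B_R},t\}^s\,dx .$$
The sum $\Sigma$ is finite, since the cubes lie in a bounded set. As $R\to\infty$, the last integral tends to
$$\int\min\{\rho_\mu,t\}^s\,dx\ge t^sm(t_k/2)\ge(2\theta)^{-N}k\,t^{s+N}.$$
So we can fix $\theta=\theta(N,p,q)$ such that $\Sigma\ge8k\,t^{s+N}$ for all large $R$.

Each term of $\Sigma$ is then at most $\Sigma/(8k)$. We can therefore form $2k$ disjoint finite groups of cubes, each contributing at least $\Sigma/(8k)$ to the sum. Within a group, combine the functions \eqref{bump} with coefficients in the unit sphere of $\ell_p$ that give equality in H\"older's inequality. Since $\delta s=s+N$, we obtain $2k$ functions as above with $\sigma=c(\Sigma/k)^{1/s}$. By (E3), both $e_k$ and $a_k$ are at least $c\Sigma^{1/s}$. Letting $R\to\infty$ gives the lower bound in item 1.

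\medskip\noindent\textbf{Step 3: a decomposition into cubes.}
Denote by $\ell(Q)$ the side of a dyadic cube $Q$, and call $Q$ \emph{heavy} if
$$|Q\cap\{\rho_\mu>\ell(Q)\}|\ge2^{-N-1}|Q| .$$
Heavy cubes have bounded sides, and by the density theorem they cover almost all of $\{\rho_\mu>0\}$. Let $\Wc$ be the family of the maximal ones. By item 3 of Lemma \ref{basic}, every $u\in U$ vanishes a.e.\ outside their union. Moreover,
\begin{equation}\label{vol}
\sum_{Q\in\Wc,\ \ell(Q)\ge\tau}|Q|\le2^{N+1}m(\tau)\qquad\forall\tau>0 .
\end{equation}
The parent of $Q\in\Wc$ is not heavy, so $\rho_\mu\le2\ell(Q)$ on at least half of $Q$. The Poincar\'e inequality then gives
$$\|u\|_Q^p:=\int_Q\big(|\nabla u|^p+\ell(Q)^{-p}|u|^p\big)dx\le C\int_Q\big(|\nabla u|^p+\rho_\mu^{-p}|u|^p\big)dx .$$
Hence $\sum_{Q\in\Wc}\|u\|_Q^p\le C$ for $u\in U$.

Fix $k$, and let $t$ be the power of $2$ with $8t_k\le t<16t_k$. Split every $Q\in\Wc$ with $\ell(Q)\ge t$ into dyadic cubes of side $t$, which we call \emph{large}. By \eqref{vol} and $m(t)\le m(t/4)<k(t/4)^N$, there are fewer than $k$ large cubes. Let $\Wc_t$ consist of the large cubes and of the cubes of $\Wc$ with side less than $t$. It still satisfies \eqref{vol}.

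Let $\Pi u$ be the mean of $u$ on each large cube, and zero elsewhere. The operator $\Pi$ has rank less than $k$ and is a contraction in every $L^r$. By the Poincar\'e inequality on the large cubes,
\begin{equation}\label{g}
\sum_{Q\in\Wc_t}\|g\|_Q^p\le C\qquad\text{for }g=u-\Pi u,\ u\in U .
\end{equation}

\medskip\noindent\textbf{Step 4: upper bound for $q\le p$.}
Put $\beta_k=\|\min\{\rho_\mu,t_k\}\|_s$. Let $\ell(x)$ be the side of the cube of $\Wc_t$ that contains $x$, and zero if there is none. By \eqref{vol} and $\ell\le t$, we have $\|\ell\|_s\le C\beta_k$. H\"older's inequality and \eqref{g} give
$$\|g\|_q\le\|\ell\|_s\,\|g/\ell\|_p\le C\beta_k .$$
By \eqref{mono}, $k^{1/N}\beta_k$ is nondecreasing. If $\beta_k$ is finite, so is $\beta_1$, and the case $k=1$, where $\Pi=0$, shows that $I$ is bounded. Hence $a_k\le C\beta_k$ for all $k$. Now (E1) with $r=1/N$ gives $e_k\le C\beta_k$.

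\medskip\noindent\textbf{Step 5: upper bound for $q>p$.}
Let $\Gamma_k$ be the supremum in item 2, and put $L_n=\log(e+n/k)\ge1$. We cover the functions $\Pi u$ and $g$ separately.

By Step 4 with $q=p$, the set $\Pi(U)$ is covered by $2^{k-1}$ balls of $L^p$ of radius $Ct_k$, centred in the range of $\Pi$. This range consists of step functions on fewer than $k$ cubes of side $t$. By (E2) with $n=k$, the part of each ball lying in this range is covered by $2^{k-1}$ balls of $L^q$ of radius $Ct_kt^{-N\alpha}k^{-\alpha}\le C\Gamma_k$.

Next we number the cubes of $\Wc_t$ as $Q_1,Q_2,\dots$ in such a way that their sides satisfy $\ell_n\le4t_n$. To do so, list them by decreasing side. Then \eqref{vol} gives $n\ell_n^N\le2^{N+1}m(\ell_n/4)$, that is, $\ell_n/4\le t_n$. If we reach a side $\tau$ that occurs infinitely often, then $m(\tau)=\infty$ and $t_n\ge\tau$ for all $n$, so the remaining cubes may be listed in any order. Since also $\ell_n\le16t_k$,
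\begin{equation}\label{Gam}
\ell_n^\delta\min\{1,L_n/k\}^\alpha\le C\Gamma_k\qquad\text{for all }n\ge1 .
\end{equation}

For $i\ge0$, the cubes of \emph{generation} $i$ are the dyadic subcubes of the $Q_n$ with side $2^{-i}\ell_n$. Let $g_i$ be the mean of $g$ on each of them, let $g_{-1}=0$, and let $d_i=g_i-g_{i-1}$. Then $g=\sum_id_i$ a.e. For $Q$ of generation $i$, put $x_Q=\ell(Q)^{N/p-1}d_i|_Q$. By \eqref{g} and the Poincar\'e inequality, after dividing $g$ by a fixed constant, we have for every $i$
$$\sum_{Q\text{ of generation }i}|x_Q|^p\le1,\qquad\|d_i\|_q=\big\|(\ell(Q)^\delta x_Q)_Q\big\|_{\ell_q}.$$
In particular, for $k=1$ we get $\|I\|\le C\sum_i2^{-i\delta}t_1^\delta\le C\Gamma_1$.

For $Q\subset Q_n$ of generation $i$, set
$$\omega_Q=L_n+iN,\qquad h_Q=\big((i+1)^2\omega_Q/k\big)^{1/p},$$
and let $z_Q\in\Z$ be $x_Q/h_Q$ rounded towards zero. Let $\tilde d_i$ be the function obtained from $d_i$ by replacing $x_Q$ with $h_Qz_Q$. We have $|x_Q-h_Qz_Q|\le\min\{1,h_Q,|x_Q|\}$. Together with \eqref{Gam} and $\omega_Q\le(1+iN)L_n$, this gives
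$$\|d_i-\tilde d_i\|_q\le\sup_Q\ \ell(Q)^\delta\min\{1,h_Q\}^{p\alpha}\le C2^{-i\delta}(i+1)^{3\alpha}\,\Gamma_k .$$
Hence $\|g-\sum_i\tilde d_i\|_q\le C\Gamma_k$.

It remains to count the families $(z_Q)$ that occur. Since $|z_Q|\le|z_Q|^p\le|x_Q|^ph_Q^{-p}$, summing over all generations gives
$$\sum_Q\omega_Q|z_Q|\le\sum_{i\ge0}\frac k{(i+1)^2}\le2k .$$
The number of integer families with this property is at most
$$e^{4k}\prod_Q\sum_{j\in\Z}e^{-2|j|\omega_Q}\le\exp\Big(4k+3\sum_{i\ge0}2^{iN}e^{-2iN}\sum_{n\ge1}\Big(e+\frac nk\Big)^{-2}\Big)\le e^{Ck}.$$

Combining the two coverings, we find an integer $b=b(N,p,q)$ such that $e_{bk}\le C\Gamma_k$ for all $k$. The sequence $\Gamma_k$ is nonincreasing, and $\Gamma_k\le C\Gamma_{2bk}$ by \eqref{mono}. This gives $e_k\le C\Gamma_k$ for $k\ge b$. For $k<b$ we use $e_k\le\|I\|\le C\Gamma_1\le C\Gamma_k$.
\end{proof}

\end{document}
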